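\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\setlist[itemize]{leftmargin=*}
\setlist[enumerate]{leftmargin=*,label=(\arabic*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\supp}{supp}
\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\tO{\widetilde{O}}
\def\A{\mathbf{A}}\def\mC{\mathbf{C}}\def\D{\mathbf{D}}
\def\mL{\mathbf{L}}\def\M{\mathbf{M}}
\def\va{\boldsymbol{a}}\def\vb{\boldsymbol{b}}\def\vc{\boldsymbol{c}}
\def\vd{\boldsymbol{d}}\def\vg{\boldsymbol{g}}\def\vh{\boldsymbol{h}}
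\def\vp{\boldsymbol{p}}\def\vr{\boldsymbol{r}}\def\vs{\boldsymbol{s}}
\def\vt{\boldsymbol{t}}\def\x{\boldsymbol{x}}\def\y{\boldsymbol{y}}
\def\sg{\boldsymbol{\sigma}}
\def\vzero{\boldsymbol{0}}\def\vone{\boldsymbol{1}}
\def\ty{\tilde{\y}}
\def\pr{\mathbf{pr}}
\def\En{\mathcal{E}}\def\Dir{\mathcal{D}}\def\Tr{\mathcal{T}}
\def\Explore{\textup{\texttt{Explore}}}
\def\Carve{\textup{\texttt{Carve}}}
\def\Nibble{\textup{\texttt{PageRank-Nibble}}}

\title{Local PageRank Computation in Nearly-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized local algorithm that finds an $\eps$-approximate PageRank vector, as defined by Andersen, Chung, and Lang (ACL), in $O(\eps^{-1}\polylog(1/\eps))$ time for every teleportation parameter $\alpha$.
The bound does not depend on $\alpha$ or on the size of the graph, and it is optimal up to the polylogarithmic factor.
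It improves the $\tO(1/(\sqrt{\alpha}\,\eps))$ bound of Cui, Wei, and Yang (2026), whose open problem it settles, and the later $\eps^{-1-o(1)}$ bound of Li, Xu, Yang, and Zhou (2026).

More generally, we solve $\ell_1$-regularized PageRank on weighted graphs in time nearly linear in the number of edges incident to the optimal support.
Consequences include local graph clustering with polylogarithmic work per unit of output volume, and a strongly local nearly-linear-time algorithm for $\ell_2$-norm flow diffusion.

The main ingredient is a procedure that explores the graph while running the cycle-toggling Laplacian solver of Kelner, Orecchia, Sidford, and Zhu.
It builds a low-stretch tree that only ever grows, and it pays for each explored edge by a decrease in electrical energy.
\end{abstract}

\section{Introduction}

The PageRank vector of a seed node is the distribution of the endpoint of a random walk that leaves the seed and stops with probability $\alpha$ at each step.
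The local push method of Andersen, Chung, and Lang~\cite{ACL07} approximates this vector to accuracy $\eps$ in $O(1/(\alpha\eps))$ time, however large the graph is.
Its output has only $O(1/\eps)$ entries.
The extra factor $1/\alpha$ matters in applications such as local clustering, where $\alpha$ is about the square of the target conductance.

Several recent papers reduce this factor.
Wei and Yang~\cite{WY26} obtained $\tO(1/\eps^2)$ time by solving linear systems on a growing active set.
Cui, Wei, and Yang~\cite{CWY26} refined that method to reach $\tO(1/(\sqrt{\alpha}\,\eps))$, and Zhou~\cite{Zho26} concurrently reached the same bound deterministically.
It is asked in \cite{CWY26} whether $\tO(1/\eps)$ is possible.
The closest result so far is due to Li, Xu, Yang, and Zhou~\cite{LXYZ26}.
They combine pushes with recursive solves on smaller and smaller subgraphs, and obtain $\eps^{-1-o(1)}$ expected work on unweighted graphs, in a model that charges nearly-linear cost for exact solves.

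A parallel line of work concerns the $\ell_1$-regularized formulation of~\cite{FRS+19}, for which Fountoulakis and Yang~\cite{FY22} asked for an accelerated local algorithm.
Here one can hope for a running time governed by the support $S^*$ of the minimizer.
The bounds of this kind in \cite{MWP23,WY26,CWY26} are all at least $|S^*|\vol(S^*)$.

In this paper, we obtain nearly-linear running times for both problems.

\subsection{Problem Formulation}

Let $G=(V,E)$ be a connected undirected simple graph with $n\ge2$ nodes and edge weights $w(e)\in[1,Z]$, where $Z$ is known.
Unweighted graphs are the case $Z=1$.
Let $\A$ be the weighted adjacency matrix, $\vd$ the vector of weighted degrees, and $\vc$ the vector that counts the neighbors of each node.
The diagonal matrices of $\vd$ and $\vc$ are $\D$ and $\mC$.
For $S\subseteq V$, put
\[
 \vol(S):=\sum_{v\in S}\vd(v),\qquad \size(S):=\sum_{v\in S}\vc(v).
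\]
Since $\vc\le\vd\le Z\vc$, we have $\size(S)\le\vol(S)$, with equality in unweighted graphs.

We charge unit cost for reading a degree or one entry of an adjacency list, for comparing node names, for an arithmetic operation on reals, and for drawing a uniform random number.
Vectors are stored sparsely, and $\polylog x$ means $\log^{O(1)}(2+x)$.

For $\alpha\in(0,1)$, the PageRank vector $\pr_\alpha(\vs)$ is determined by $\pr_\alpha(\vs)=\alpha\vs+(1-\alpha)\A\D^{-1}\pr_\alpha(\vs)$.
A \emph{source distribution} is a vector $\vs\ge\vzero$ with $\|\vs\|_1=1$.
A single seed node corresponds to $|\supp(\vs)|=1$.

\begin{definition}[\cite{ACL07}]
A vector $\vp\ge\vzero$ is an \emph{ACL $\eps$-approximate PageRank vector} for $\vs$ if $\vp=\pr_\alpha(\vs-\vr)$ for some $\vr$ with $\vzero\le\vr\le\eps\vd$.
\end{definition}

\paragraph{$\ell_1$-regularized PageRank.}
For $\rho>0$, this problem asks to minimize
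\[
 \psi_\rho(\x):=\tfrac12\x^\top\bigl(\D-(1-\alpha)\A\bigr)\x-\alpha\,\vs^\top\x+\alpha\rho\|\D\x\|_1
\]
over $\R^V$.
We write $\x^*$ for the minimizer and $S^*$ for its support.
One always has $\vol(S^*)\le1/\rho$.

\subsection{Our Main Results}

\begin{theorem}\label{thm:ACL}
There is an algorithm that takes a source distribution with $k$ nonzero entries and parameters $\alpha,\eps,\delta\in(0,1)$, and with probability at least $1-\delta$:
\begin{itemize}
\item outputs an ACL $\eps$-approximate PageRank vector whose support has volume at most $2/\eps$;
\item takes time
\[
 O\Bigl(\Bigl(k+\frac1\eps\Bigr)\polylog\frac{kZ}{\eps\delta}\Bigr).
\]
\end{itemize}
\end{theorem}

For a seed node in an unweighted graph, the time is $O(\eps^{-1}\polylog(1/(\eps\delta)))$, with no dependence on $\alpha$.
The factor $1/\eps$ is needed just to write the output (cf.~\cite{LXYZ26}).
Indeed, let $\alpha\le1/2$ and $\eps\le1/4$, and seed the center of a star with $\lfloor1/(4\eps)\rfloor$ leaves.
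The residue bound at the center $v$ forces $\vp(v)/(\alpha\vd(v))\ge3\eps$.
A leaf outside the support would then have residue at least $3\eps/2$.

Our second result is sensitive to the size of the true solution.

\begin{theorem}\label{thm:reg}
There is an algorithm that takes a source distribution with $k$ nonzero entries and parameters $\alpha,\rho,\xi,\delta\in(0,1)$, and with probability at least $1-\delta$:
\begin{itemize}
\item outputs $\tilde\x$ such that $\vzero\le\tilde\x\le\x^*$, $\psi_\rho(\tilde\x)-\psi_\rho(\x^*)\le\xi$, and $\D\tilde\x$ is an ACL $(2\rho)$-approximate PageRank vector;
\item takes time
\[
 O\Bigl(\bigl(k+\size(S^*)\bigr)\polylog\frac{kZ}{\alpha\rho\xi\delta}\Bigr).
\]
\end{itemize}
\end{theorem}

The algorithm is not told $\size(S^*)$.
Since $\size(S^*)\le\vol(S^*)\le1/\rho$, Theorem~\ref{thm:reg} improves both running-time bounds that \cite{CWY26} gives for this problem, up to polylogarithmic factors.

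\subsection{Applications}

\paragraph{Local graph clustering.}
With Theorem~\ref{thm:ACL}, the \Nibble{} algorithm of \cite{ACL07} does polylogarithmic work per unit of output volume, for every target conductance.

\paragraph{Flow diffusion.}
Chen, Peng, and Wang~\cite{CPW21} solved $\ell_2$-norm flow diffusion in time nearly linear in the size of the whole graph, and asked for a strongly local analogue.
We give one for the degree-proportional sinks of~\cite{FWY20}.

\paragraph{Effective resistance estimation.}
In the reduction of \cite{CWY26}, our primitive lowers the two exponents of the truncation length from $4/3$ and $7/4$ to $1$ and $3/2$.

\subsection{Technical Overview}

Once a small superset of $S^*$ is known, the global solver of \cite{CPW21} finishes the job.
The difficulty is to find such a set, because each new node changes the potentials that decide where to look next.
Active-set methods recompute these potentials with a linear solver after every expansion.
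We instead let the graph grow \emph{during} a single run of a solver.

Consider $\M=\D-\A+\gamma\mC$, the matrix of an electrical network in which every node leaks to a common ground.
We keep a flow from the sources to the ground, together with a spanning tree that turns the flow into node potentials.
If a boundary node has high potential, we explore beyond it and send flow into the newly found leaks.
The energy drops by an amount proportional to the work done.
Otherwise we adjust the flow around a random cycle, as in \cite{KOSZ13}.
This step also reduces the energy in expectation, unless the potentials are nearly consistent with the flow.
In that case, truncating the potentials gives a test vector showing that the explored set already captures a $1/\polylog$ fraction of the true energy.

This plan needs a tree of low stretch in a graph that is revealed adaptively.
We obtain one by choosing how the graph is revealed.
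We explore in balls, and a ball at level $i$ has size at most about $2^i$ and radius about $R_i=2^{-i}/\gamma$.
A ball that reaches size $2^i$ leaks enough to justify a direct edge of resistance $R_i$ to the ground.
A ball that stops earlier has a small boundary, so its outgoing edges can afford cycles of resistance about $R_i$ that pass through the ground.
As a result, no tree edge is ever removed.

Three outer loops of polylogarithmic length complete the algorithm.
Doubling $\gamma$ spreads the source mass in the $\ell_2$ sense.
Repeating this on the mass that is still too concentrated spreads it entrywise.
Finally, lowering the residue threshold geometrically to $\rho$ keeps the ratio of moved mass to available slack at $O(\size(S^*))$.

\subsection{Other Related Work}

Several of our tools are borrowed.
The cycle updates and the formula for their expected gain are from \cite{KOSZ13}.
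Ball growing is due to Awerbuch~\cite{Awe85}, and we use the continuous volume argument of \cite{GVY96}.
Low-stretch trees on several copies of the nodes appear in \cite{CMP+14}.
The accounting for our tethered clusters resembles expander trimming~\cite{SW19}.
Lemma~\ref{lem:least} is the least action principle known from the divisible sandpile~\cite{LP10}.
Solving a restricted problem on an explored set follows \cite{MWP23,WY26}, and an artificial leak is also used to pay for discovery in \cite{LXYZ26}.

\subsection{Future Directions}

We have not optimized the exponent of the logarithm, and it is large.
Our algorithm also makes $\tO(1/\eps)$ graph queries, where local push makes $O(1/\eps)$.
We leave open whether the same running time can be reached deterministically.

\subsection{Paper Organization}

Section~\ref{sec:prelim} collects the known results that we use.
Section~\ref{sec:explore} presents the exploration algorithm, Section~\ref{sec:main} derives the main theorems from it, and Section~\ref{sec:apps} contains the applications.

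\section{Preliminaries}\label{sec:prelim}

Inequalities between vectors and the positive part $(\cdot)_+$ are entrywise.
A subscript $S\subseteq V$ denotes a subvector or a principal submatrix, and $\|\x\|_{\M}:=(\x^\top\M\x)^{1/2}$.
Let
\[
 \mL:=\D-\A,\qquad \mL_\alpha:=\D-(1-\alpha)\A=(1-\alpha)\mL+\alpha\D .
\]
We use the standard fact that a positive definite matrix with nonpositive off-diagonal entries has an entrywise nonnegative inverse.
The \emph{length} of an edge $e$ is $1/w(e)$, and distances refer to these lengths.
The total weight of the edges between disjoint sets $S$ and $S'$ is $w(S,S')$.

We rely on three published algorithms.
In the last two, the dependence on $\delta$ comes from repeating the algorithm with a time limit and keeping the output with the best objective value.

\begin{theorem}[Low-stretch trees~\cite{EEST08}]\label{thm:lst}
Given a connected weighted graph with $m$ edges and a root within distance $t$ of all nodes, one can find in $O(m\log^2 (2m))$ time a spanning tree in which the root is within distance $4t$ of all nodes and
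$\sum_{uv}w(uv)\,\mathrm{dist}_{\mathrm{tree}}(u,v)=O(m\log^3 (2m))$, where the sum is over all edges.
\end{theorem}

\begin{theorem}[SDD solver~\cite{ST14}]\label{thm:sdd}
Let $\M$ be positive definite, symmetric, and diagonally dominant, with $m$ nonzero entries.
Given $\vb$, in time $O(m\polylog(m/(\mu\delta)))$ one can find $\x$ that satisfies $\|\x-\M^{-1}\vb\|_{\M}\le\mu\|\M^{-1}\vb\|_{\M}$ with probability at least $1-\delta$.
\end{theorem}

\begin{theorem}[Global flow diffusion~{\cite[Theorem~1.1]{CPW21}}]\label{thm:cpw}
Let $\mL'$ be the Laplacian of a connected graph with $m$ edges and weights in $[1/Y,Y]$.
Let $\vone^\top\vb\ge0$ and $\|\vb\|_\infty\le Y$, and let $\mathrm{OPT}$ be the minimum of $\frac12\x^\top\mL'\x+\vb^\top\x$ over $\x\ge\vzero$.
In time $O(m\polylog(mY/(\mu\delta)))$ one can find $\x\ge\vzero$ whose objective value is at most $\mathrm{OPT}+\mu|\mathrm{OPT}|$ with probability at least $1-\delta$.
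\end{theorem}

\subsection{Properties of PageRank}

Fix a source distribution $\vs$ and $\alpha\in(0,1)$.
The \emph{residue} of $\y\in\R^V$ is $\vr(\y):=\vs-\mL_\alpha\y$.
Directly from the definitions,
\begin{equation}\label{eq:invariant}
 \alpha\D\y=\pr_\alpha\bigl(\vs-\vr(\y)\bigr),\qquad \alpha\,\vd^\top\y+\vone^\top\vr(\y)=1 .
\end{equation}
If $\y(v)=0$, then $\vr(\y)(v)=\vs(v)+(1-\alpha)(\A\y)(v)$.
This is nondecreasing in $\y$, and it is nonnegative when $\y\ge\vzero$.

For a threshold vector $\vt\ge\vzero$, let $\y^{\vt}$ minimize
\[
 \varphi_{\vt}(\y):=\tfrac12\y^\top\mL_\alpha\y+(\vt-\vs)^\top\y
\]
over $\y\ge\vzero$.
The optimality conditions say that $\vr(\y^{\vt})\le\vt$, with equality on $\supp(\y^{\vt})$.
In particular, $\vr(\y^{\vt})\ge\vzero$.
Write $\y^*:=\y^{\rho\vd}$.
Taking entrywise absolute values does not increase $\psi_\rho$, and $\psi_\rho(\alpha\y)=\alpha^2\varphi_{\rho\vd}(\y)$ for $\y\ge\vzero$.
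Hence $\x^*=\alpha\y^*$.
By \eqref{eq:invariant}, $\vol(S^*)\le1/\rho$ and $\vd^\top\y^*\le1/\alpha$.

\begin{lemma}\label{lem:least}
If $\y\ge\vzero$ and $\vr(\y)\le\vt$, then $\y^{\vt}\le\y$.
\end{lemma}

\begin{proof}
For $S=\supp(\y^{\vt})$ we have $(\mL_\alpha)_S\,\y_S\ge(\mL_\alpha\y)_S\ge(\vs-\vt)_S=(\mL_\alpha)_S\,\y^{\vt}_S$.
Multiply by the nonnegative matrix $(\mL_\alpha)_S^{-1}$.
\end{proof}

\begin{lemma}\label{lem:restricted}
Let $\vzero\le\vt\le2\vd$ and $\zeta\in(0,1)$.
Given $U\supseteq\supp(\y^{\vt})$, one can find $\ty\ge\vzero$ supported in $U$ such that $\|\ty-\y^{\vt}\|_\infty\le\zeta$ with probability at least $1-\delta$.
The time is $O(\size(U)\polylog(\size(U)Z/(\alpha\zeta\delta)))$.
\end{lemma}

\begin{proof}
If $\alpha\ge1/2$, iterate $\y\mapsto(\D^{-1}(\vs-\vt+(1-\alpha)\A\y))_+$ on the coordinates in $U$, starting from $\vzero$.
This map contracts $\ell_\infty$ distances by a factor $1/2$, fixes $\y^{\vt}$, and moves $\vzero$ by at most $1$.
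So $O(\log(2/\zeta))$ iterations suffice.

If $\alpha<1/2$, then $(\mL_\alpha)_U$ is the restriction of the Laplacian $\mL'$ of a connected graph on $U$ and one extra node $o$, with weights in $[\alpha,\vol(U)]$.
Put $\vb_U:=(\vt-\vs)_U$ and $\vb(o):=\|\vb_U\|_1$.
For any $\x\ge\vzero$, the vector $\ty:=(\x_U-\x(o)\vone)_+$ satisfies $\varphi_{\vt}(\ty)\le\frac12\x^\top\mL'\x+\vb^\top\x$.
This holds because shifting and truncating enlarge no difference across an edge and change each entry by at most $\x(o)$.
Equality holds when $\x(o)=0$, so the two problems have the same optimum.
Since $\mL_\alpha\succeq\alpha\mathbf I$, this optimum lies in $[-1/(2\alpha),0]$.
Theorem~\ref{thm:cpw} and strong convexity then give $\frac\alpha2\|\ty-\y^{\vt}\|_2^2\le\mu/(2\alpha)$.
Take $\mu=(\alpha\zeta)^2$.
\end{proof}

\begin{lemma}\label{lem:range}
If $\y,\sg\ge\vzero$ and $\mL\y\le\sg$, then $\max\y-\min\y\le\|\sg\|_1\,|\supp(\y)|$.
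\end{lemma}

\begin{proof}
Let $uv$ be an edge with $\y(u)>\y(v)$.
Summing $\mL\y\le\sg$ over the nodes of value at least $\y(u)$ gives $\y(u)-\y(v)\le\|\sg\|_1$.
Some path with at most $|\supp(\y)|$ edges joins a maximum of $\y$ to a minimum.
\end{proof}

\section{The Exploration Algorithm}\label{sec:explore}

The parameter $\alpha$ plays no role in this section.
For $\gamma>0$, let $\M=\M_\gamma:=\mL+\gamma\mC$.
For $W\subseteq V$, define
\begin{equation}\label{eq:P}
 P_W(\sg):=\sg_W^\top(\M_W)^{-1}\sg_W=\max_{\x\ne\vzero,\ \supp(\x)\subseteq W}\frac{(\sg^\top\x)^2}{\x^\top\M\x},
\end{equation}
with $P_\varnothing:=0$ and $P:=P_V$.
Given an integer budget $N\ge2$, set
\[
 \ell:=\lceil\log_2(8N)\rceil\ge4,\qquad \kappa:=2^{15}\ell^4 .
\]
The goal of this section is the following lemma.

\begin{lemma}\label{lem:explore}
Let $\sg$ be a source distribution with $k$ nonzero entries.
The algorithm $\Explore(\sg,\gamma,N,\delta)$ takes $O((N+k)\polylog((N+k)/\delta))$ time and returns a set $W$ with $\size(W)\le3N$.
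With probability at least $1-\delta$,
\[
 P(\sg)\le\kappa\max\Bigl\{P_W(\sg),\ \frac1{\gamma N}\Bigr\}.
\]
\end{lemma}

\subsection{Algorithm Description and Basic Properties}

\paragraph{Clusters.}
For each \emph{level} $i\ge0$, put $R_i:=2^{-i}/\gamma$.
Each level has its own family of disjoint clusters in $G$, initially empty.
A node in no level-$i$ cluster is \emph{free} at level $i$.
Clusters never change once they are created.
They are of three kinds: \emph{heavy}, \emph{tethered}, and \emph{light}.
The first two kinds are called \emph{grounded}.

Let $F$ be the set of free nodes at level $i$, and let $v\in F$.
The operation $\Carve(v,i)$ runs Dijkstra's algorithm in $G[F]$ from the \emph{center} $v$.
It adds nodes to a set $Q$ one at a time, in order of distance, and tests the following after each addition.
\begin{enumerate}
\item If $\size(Q)\ge2^i$, it stops. The cluster $Q$ is heavy and has \emph{rank} $0$.
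\item Otherwise, if $w(Q,F\setminus Q)\le\size(Q)/R_i$, it stops.
Consider the edges of length at most $R_i$ from $Q$ to grounded clusters of level $i$.
If their total weight is at most $2\size(Q)/R_i$, then $Q$ is light.
If not, $Q$ is tethered.
Its \emph{tether} is one of these edges that leads to a cluster of least rank, and its rank is that rank plus one.
\end{enumerate}
The \emph{charge} of $Q$ is $\omega(Q):=\min\{\size(Q),2^i\}$.
We have
\begin{equation}\label{eq:charge}
 |Q|\le\omega(Q)\le\frac1{\gamma R_i}.
\end{equation}
Carving reads $O(\omega(Q))$ list entries, since the list of the last node of a heavy cluster is not scanned.

\begin{lemma}\label{lem:carve}
After any sequence of calls at level $i$, the following hold.
\begin{enumerate}
\item Every node of a cluster $Q$ is within distance $2iR_i$ of its center in $G[Q]$.
\item If the tethered clusters have total size $X\ge1$, then all ranks are at most $1+\log_2X$.
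\item $\sum_Q w(Q,V\setminus Q)\le(5/R_i)\sum_Q\size(Q)$, where both sums are over the light clusters.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\lambda(u)$ be the distance from the center to $u$ in $G[F]$, and let $t$ be its value at the last node of $Q$.
For $0\le x<t$, the ball $B_x:=\{u:\lambda(u)\le x\}$ was tested and met neither stopping condition.
Define
\[
 \Phi(x):=1+\sum_{uu'\in E(G[F])}w(uu')\,\bigl|\min\{\lambda(u),x\}-\min\{\lambda(u'),x\}\bigr| .
\]
Each summand is at most $1$, and it vanishes unless the edge touches $B_x$.
So $\Phi(x)\le1+\size(B_x)\le\min\{2\size(B_x),2^i\}$.
The function $\Phi$ is continuous and piecewise linear, with slope
\[
 w(B_x,F\setminus B_x)>\size(B_x)/R_i\ge\Phi(x)/(2R_i).
\]
Since $\Phi(0)=1$, we get $e^{t/(2R_i)}\le2^i$.

(2) For $q\ge1$, let $X_q$ be the total size of the clusters of rank at least $q$.
A cluster $Q$ of rank at least $q+1$ sends weight more than $2\size(Q)/R_i$ to earlier clusters of rank at least $q$.
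These earlier clusters are tethered, and each such edge led to a free node when the earlier cluster was carved.
All these edges together therefore weigh at most $X_q/R_i$.
Hence $X_{q+1}\le X_q/2$.

(3) When a light cluster $Q$ is carved, it sends weight at most $\size(Q)/R_i$ to free nodes.
To grounded clusters it sends at most $2\size(Q)/R_i$ along edges of length at most $R_i$, and at most $\size(Q)/R_i$ along longer edges.
Each of its remaining boundary edges leads to an earlier light cluster, for which it was an edge to a free node.
Summed over $Q$, these remaining edges weigh at most $\sum_Q\size(Q)/R_i$.
\end{proof}

\paragraph{The network.}
The algorithm grows an electrical network $H$, which may have parallel edges, and a spanning tree $\Tr$ of $H$.
The vertices of $H$ are a \emph{ground} $\bot$ and a \emph{copy} $(v,i)$ of every node $v$ in a level-$i$ cluster.
We identify a cluster with its set of copies.
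An edge $e$ of $H$ has a resistance $r_e$ and a conductance $1/r_e$.
A copy of an edge of $G$ has conductance equal to its weight.
Carving a cluster $Q$ adds the following edges.
\begin{itemize}
\item \emph{Inner edges.}
If $Q$ is light, we copy all edges of $G[Q]$, and put into $\Tr$ the tree of Theorem~\ref{thm:lst} rooted at the center.
If $Q$ is grounded, we copy only its shortest-path tree, and put it into $\Tr$.
\item A \emph{ground edge} of conductance $\gamma\,\omega(Q)$ from the center to $\bot$.
It belongs to $\Tr$ exactly when $Q$ is heavy, and then its resistance is $R_i$.
\item If $Q$ is tethered, a copy of its tether, which belongs to $\Tr$.
\end{itemize}
A light cluster is joined to the rest of $\Tr$ by a link, defined below.

\paragraph{The flow.}
Initially we call $\Carve(v,0)$ for every $v\in\supp(\sg)$.
This creates a heavy singleton, and we send $\sg(v)$ units of flow along its ground edge.
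Edges added later start with zero flow, and the flow $f$ is changed only around cycles.
So $f$ always routes $\sg(v)$ units from each $(v,0)$ to $\bot$.
Its \emph{energy} $\En:=\sum_er_ef_e^2$ is positive, and initially $\En\le1/\gamma$.

The \emph{voltage} of an oriented edge is $r_ef_e$.
Voltages and resistances of paths and cycles are sums over their edges.
The \emph{potential} $z(a)$ of a vertex $a$ is the voltage of the tree path from $a$ to $\bot$, and its \emph{depth} is the resistance of that path.
To \emph{relax} a cycle of voltage $\nu$ and resistance $r$ is to subtract $\nu/r$ units of flow around it.
This decreases $\En$ by exactly $\nu^2/r$.
For an edge $e\notin\Tr$, let $K_e$ be the cycle it closes in $\Tr$, and put
\[
 \tau_e:=r(K_e)/r_e,\qquad \tau:=\sum_{e\notin\Tr}\tau_e .
\]

\paragraph{Probes.}
A \emph{probe} $p$ is a pending request to reach a light copy of a node.
It has a weight $w_p$, a \emph{position} in $H$, and a \emph{target} $(v,i)$ that need not exist yet.
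There are two kinds.
\begin{itemize}
\item Each $v\in\supp(\sg)$ has a \emph{source probe} with weight $\gamma N\sg(v)$, position $(v,0)$, and target $(v,1)$.
\item Suppose a light cluster $Q$ is carved at level $i$. Then $i\ge1$, since all clusters of level $0$ are heavy.
Each edge $uv$ of $G$ with $u\in Q$ and $v\notin Q$ gets a \emph{boundary probe} with weight $w(uv)$, position $(u,i)$, and target $(v,j)$.
Here $j$ is the largest level below $i$ with $R_j\ge1/w(uv)$, or $j=0$ if there is none.
\end{itemize}
The choice of $j$ ensures that
\begin{equation}\label{eq:first}
 1/R_j\le w(uv)+\gamma,\qquad w(uv)R_j\le2+2w(uv)R_i .
\end{equation}
A probe is \emph{live} until it retires.
To \emph{fire} a live probe $p$ with position $a$ and target $(v,i)$, we do the following.
\begin{enumerate}
\item If $v$ is free at level $i$, call $\Carve(v,i)$ and add the resulting edges and probes.
\item Add a \emph{link} of conductance $w_p+1/R_i$ between $a$ and $(v,i)$.
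It belongs to $\Tr$ exactly when step~(1) created a light cluster.
\item If step~(1) created a cluster, relax the cycle formed by the tree path from $\bot$ to $a$, the link, and the new ground edge.
\item Move $p$ to $(v,i)$. If this copy is in a light cluster, retire $p$. Otherwise give it the target $(v,i+1)$.
\end{enumerate}
The links created by one probe form a path, which we call its \emph{trail}.
Each new cluster is attached to $\Tr$ by exactly one edge, so $\Tr$ remains a spanning tree and existing tree paths never change.

Algorithm~\ref{alg:explore} puts these operations together.
It uses the bound $\bar\tau=O((N+k)\ell^3)$ of Lemma~\ref{lem:stretch}, and estimates $\tilde z$ of the potentials that are described in Section~\ref{sec:impl}.
A \emph{checkpoint} is the moment just before line~\ref{line:random} is executed.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\Explore(\sg,\gamma,N,\delta)$}\label{alg:explore}
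$\En_{\min}\gets2^{12}\ell^2/(\gamma N)$, \quad $T\gets\lceil4\bar\tau\ln(2N/\delta)\rceil+1$\;
create the initial clusters, the initial flow, and the source probes\;
\For{$T$ \textup{rounds}}{
 \While{\textup{true}}{
  \If{$\En\le\En_{\min}$, \textup{or the clusters carved by firings have total charge at least} $N$}{
   \Return{\textup{the union $W\subseteq V$ of the light clusters}}\label{line:early}\;
  }
  $p\gets$ a live probe whose position $a$ maximizes $\tilde z(a)$\;
  \leIf{$p$ \textup{exists and} $z(a)\ge\En/16$}{fire $p$}{leave the while loop}
 }
 if $\tau>0$, draw $e\notin\Tr$ with probability $\tau_e/\tau$ and relax $K_e$\label{line:random}\;
}
\Return{\textup{the union $W\subseteq V$ of the light clusters}}\;
\end{algorithm}

The lemmas in the rest of this subsection and in the next one hold whatever the values of $\tilde z$ are.

\begin{lemma}\label{lem:depth}
The following hold throughout the algorithm.
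\begin{enumerate}
\item The clusters carved by firings have total charge less than $3N$. All levels and ranks are less than $\ell$, so each trail has at most $\ell$ links.
\item A copy at level $i$ has depth at most $5\ell^2R_i$ if its cluster is grounded, and at most $13\ell^2R_i$ if it is light.
The position of a live probe with target level $i$ has depth at most $10\ell^2R_i$.
\item Every tree path to $\bot$ meets at most $2\ell$ clusters.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We show by induction that each firing has a target level $i$ with $2^i\le2N$.
This is clear if $i\le1$, or if $i$ is below the level of an existing cluster.
Otherwise the probe sits in a grounded cluster of level $i-1\ge1$.
That level then contains a heavy cluster, which an earlier firing carved with charge $2^{i-1}$.
The algorithm has not returned, so $2^{i-1}<N$.
Thus $i\le\ell-2$, and the total charge stays below $N+2N$.
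By Lemma~\ref{lem:carve}(2), ranks are at most $\log_2(6N)<\ell$.

(2) From a grounded cluster, the path to $\bot$ crosses at most $\ell$ clusters of the same level, with decreasing ranks.
Each contributes at most $4\ell R_i$ inside and at most $R_i$ for the edge that leaves it.
The total is at most $5\ell^2R_i$.

The other two claims follow together by induction on time.
A live probe with target level $i$ sits in a grounded cluster of level $i-1$ or in a light cluster of level at least $i+1$.
Its depth is at most $10\ell^2R_i$ in both cases.
A new light cluster of level $i$ hangs from such a position by a link of resistance at most $R_i$.
Its own tree has depth at most $8\ell R_i$, and $10\ell^2+1+8\ell\le13\ell^2$.

(3) The path crosses light clusters of strictly increasing levels, and then at most $\ell$ grounded clusters.
\end{proof}

\begin{lemma}\label{lem:stretch}
Throughout the algorithm, $\tau\le\bar\tau$, where $\bar\tau$ is an absolute constant times $(N+k)\ell^3$.
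\end{lemma}

\begin{proof}
Inner edges contribute $O(N\ell^3)$ by Theorem~\ref{thm:lst}.
Each of the at most $3N$ ground edges outside $\Tr$ contributes at most $1+13\ell^2$, by \eqref{eq:charge} and Lemma~\ref{lem:depth}.
A link of a probe $p$ into level $i$ contributes at most $1+23\ell^2(w_pR_i+1)$.
Along a trail, $R_i$ halves at each step.
So a probe with first target level $j$ contributes $O(\ell^3+\ell^2w_pR_j)$ in total.

There are at most $3N+k$ probes.
The sum of $w_pR_j$ over the source probes is at most $N$.
By \eqref{eq:first} and Lemma~\ref{lem:carve}(3), the sum over the boundary probes is at most $12$ times the total size of the light clusters, which is $O(N)$.
\end{proof}

\subsection{Bounding the Energy}

We first show that exploration is paid for by the energy.

\begin{lemma}\label{lem:pay}
If the algorithm returns in line~\ref{line:early}, then $\En\le\En_{\min}$.
\end{lemma}

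\begin{proof}
Consider a firing from position $a$ that carves a cluster of level $i$ and charge $\omega$.
The new link and ground edge carry no flow, so the relaxed cycle has voltage $z(a)\ge\En/16$, up to sign.
By Lemma~\ref{lem:depth} and \eqref{eq:charge}, its resistance is at most
\[
 10\ell^2R_i+R_i+\frac1{\gamma\omega}\le\frac{16\ell^2}{\gamma\omega}.
\]
So $\En$ decreases by at least $\gamma\omega\En^2/(2^{12}\ell^2)$, and $1/\En$ increases by at least $\gamma\omega/(2^{12}\ell^2)$.
No operation increases $\En$.
Once the charges sum to at least $N$, we therefore have $1/\En\ge1/\En_{\min}$.
\end{proof}

Next we compare $H$ with $G$.
For a function $y$ on the vertices of $H$ and an edge $e$ oriented from $a$ to $b$, write $\nabla_ey:=y(a)-y(b)$.
Let $\Dir(y):=\sum_e(\nabla_ey)^2/r_e$.
If $y(\bot)=0$, flow conservation gives
\begin{equation}\label{eq:conservation}
 \sum_v\sg(v)\,y(v,0)=\sum_ef_e\nabla_ey .
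\end{equation}
Now let $y$ be a function on a cluster $Q$ with center $o$, and let $\Dir_Q(y):=\sum_{uv\in E(G[Q])}w(uv)(y(u)-y(v))^2$.
The Cauchy--Schwarz inequality along a shortest path, Lemma~\ref{lem:carve}(1), and \eqref{eq:charge} give
\begin{equation}\label{eq:poincare}
 \gamma\,\omega(Q)\,\bigl(y(u)-y(o)\bigr)^2\le2\ell\,\Dir_Q(y)\qquad\text{for all }u\in Q .
\end{equation}

\begin{lemma}\label{lem:dominate}
Throughout the algorithm, $P(\sg)\le6\ell^2\En$.
\end{lemma}

\begin{proof}
Given $\x\in\R^V$, set $y(v,i):=\x(v)$ and $y(\bot):=0$.
We bound the contribution of one level to $\Dir(y)$.

Its inner edges and tethers are copies of distinct edges of $G$, so they contribute at most $\x^\top\mL\x$.

A link joins copies of different nodes only if it is the first link of a boundary probe.
The light clusters of one level create at most two probes for each edge $uv$ of $G$.
By \eqref{eq:first}, their first links have conductance at most $2w(uv)+\gamma$.
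So these links contribute at most $4\x^\top\mL\x+4\gamma\x^\top\mC\x$.

For the ground edge of a cluster $Q$ with center $o$, apply \eqref{eq:poincare} to a node $u\in Q$ that minimizes $\x(u)^2$.
This gives
\[
 \gamma\,\omega(Q)\,\x(o)^2\le2\gamma\sum_{v\in Q}\vc(v)\x(v)^2+4\ell\,\Dir_Q(\x).
\]
So the ground edges of one level contribute at most $4\ell\,\x^\top\M\x$.

Summing over the levels, $\Dir(y)\le\ell(5+4\ell)\,\x^\top\M\x\le6\ell^2\x^\top\M\x$.
By \eqref{eq:conservation} and Cauchy--Schwarz, $(\sg^\top\x)^2\le\En\,\Dir(y)$.
The lemma follows from \eqref{eq:P}.
\end{proof}

For each edge let $\nu_e:=\nabla_ez-r_ef_e$.
This is zero on $\Tr$, and for $e\notin\Tr$ it is the voltage of $K_e$, up to sign.
Define the \emph{gap} $\Gamma:=\sum_e\nu_e^2/r_e$.
The following key lemma turns a state with small gap and low probes into a test vector supported on the explored set.

\begin{lemma}\label{lem:certificate}
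Suppose that $\En\ge\En_{\min}$, that $\Gamma\le\En/4$, and that the position of every live probe has potential at most $\En/8$.
Then the current union $W$ of the light clusters satisfies $P_W(\sg)\ge\En/(108\ell)$.
\end{lemma}

\begin{proof}
By \eqref{eq:conservation}, Cauchy--Schwarz, and the triangle inequality,
\begin{equation}\label{eq:z}
 \sum_v\sg(v)z(v,0)\ge\En-\sqrt{\En\Gamma}\ge\frac{\En}2,\qquad
 \Dir(z)\le\bigl(\sqrt{\En}+\sqrt\Gamma\bigr)^2\le\frac{9\En}4 .
\end{equation}
Put $\theta:=\En/8$.
Let $\x(v)$ be the maximum of $0$ and the numbers $z(v,i)-\theta$, over all light copies $(v,i)$ of $v$.
Then $\supp(\x)\subseteq W$.

\paragraph{Trails.}
Let $p$ be a probe whose targets are copies of $v$.
Let $a_p$ and $b_p$ be its first and current positions, and let $\Delta_p:=|z(a_p)-z(b_p)|$.
If $p$ has retired, then $b_p$ is a light copy of $v$.
If $p$ is live, then $z(b_p)\le\theta$.
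In both cases $\x(v)\ge z(b_p)-\theta$.
The trail of $p$ has at most $\ell$ links, each of conductance at least $w_p$.
Writing $\Dir_p$ for their contribution to $\Dir(z)$, we obtain
\begin{equation}\label{eq:trail}
 \x(v)\ge z(a_p)-\theta-\Delta_p,\qquad w_p\Delta_p^2\le\ell\,\Dir_p .
\end{equation}

\paragraph{The numerator.}
Let $p(v)$ be the source probe of $v$.
By Jensen's inequality, \eqref{eq:trail}, and $1/(\gamma N)\le\En/(2^{12}\ell^2)$,
\[
 \sum_v\sg(v)\Delta_{p(v)}\le\Bigl(\sum_v\sg(v)\Delta_{p(v)}^2\Bigr)^{1/2}
 \le\Bigl(\frac{\ell\,\Dir(z)}{\gamma N}\Bigr)^{1/2}\le\frac{\En}{24}.
\]
Together with \eqref{eq:z} and \eqref{eq:trail}, this gives $\sg^\top\x\ge\En/2-\En/8-\En/24=\En/3$.

\paragraph{The denominator.}
Let $uv$ be an edge of $G$ with $\x(u)>\x(v)$.
Then $\x(u)=z(u,i)-\theta$ for a copy $(u,i)$ in some light cluster $Q$.
If $v\in Q$, then $\x(u)-\x(v)\le z(u,i)-z(v,i)$, and $H$ has an inner edge of conductance $w(uv)$ between these copies.
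If $v\notin Q$, then $uv$ has a boundary probe $p$ with $a_p=(u,i)$.
In that case \eqref{eq:trail} gives $w(uv)(\x(u)-\x(v))^2\le\ell\,\Dir_p$.
Different edges of $G$ use disjoint sets of edges of $H$ here.
Hence $\x^\top\mL\x\le\ell\,\Dir(z)$.

For a light cluster $Q$ with center $o$, we have $\size(Q)=\omega(Q)$, so \eqref{eq:poincare} yields
\[
 \gamma\size(Q)\max_{a\in Q}z(a)^2\le2\gamma\,\omega(Q)z(o)^2+4\ell\,\Dir_Q(z).
\]
The right side is at most $4\ell$ times the contribution of the inner edges and the ground edge of $Q$ to $\Dir(z)$.
Summing over the light clusters gives $\gamma\x^\top\mC\x\le4\ell\,\Dir(z)$.

Therefore $\x^\top\M\x\le5\ell\,\Dir(z)\le12\ell\En$, and $P_W(\sg)\ge(\En/3)^2/(12\ell\En)$.
\end{proof}

\begin{lemma}\label{lem:rounds}
With probability at least $1-\delta/2$, either the algorithm returns in line~\ref{line:early}, or $\Gamma\le\En/4$ at some checkpoint.
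\end{lemma}

\begin{proof}
As in \cite{KOSZ13}, the expected decrease of $\En$ in line~\ref{line:random}, given the past, is
\[
 \sum_{e\notin\Tr}\frac{\tau_e}{\tau}\cdot\frac{\nu_e^2}{r(K_e)}=\frac\Gamma\tau\ge\frac{\Gamma}{\bar\tau}.
\]
Let $X_j$ be the energy at checkpoint $j$ if this checkpoint is reached and $\Gamma>\En/4$ at each of the first $j$ checkpoints.
Otherwise let $X_j:=0$.
Firings do not increase the energy, so $\mathbb E[X_{j+1}]\le(1-1/(4\bar\tau))\,\mathbb E[X_j]$.
Also $X_1\le1/\gamma$.
If the conclusion fails, then $X_T>\En_{\min}\ge1/(\gamma N)$.
By Markov's inequality, this has probability at most $Ne^{-(T-1)/(4\bar\tau)}\le\delta/2$.
\end{proof}

\subsection{Tracking the Potentials}\label{sec:impl}

One relaxation can change many potentials by different amounts, which makes the exact maximum hard to maintain.
We therefore move the whole voltage change within a cluster to a single random edge.
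This shifts the estimates in one subtree by a common amount.

\begin{lemma}\label{lem:impl}
Algorithm~\ref{alg:explore} can be implemented in $O((N+k)\polylog((N+k)/\delta))$ time so that, with probability at least $1-\delta/2$, we have $|\tilde z(a)-z(a)|\le\En/32$ for all $a$ at all checkpoints.
\end{lemma}

\begin{proof}
Let $Y:=T+3N+k$.
There are at most $Y$ copies, fewer than $Y$ relaxations, and at most $\ell(3N+k)$ firings.
Using balanced search trees as dictionaries, carving and tree construction take $O(Y\polylog Y)$ time in total.

\paragraph{Exact values.}
The tree edges of any relaxed cycle form a path.
By Lemma~\ref{lem:depth}(3), this path meets at most $4\ell$ clusters.
Its intersection with each of them is a subpath, which we call a \emph{segment}.
The tree inside a cluster is static.
A heavy-path decomposition with range trees therefore lets us add flow along a segment, and read its voltage and resistance, in $O(\ell^2)$ time.
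So relaxing a cycle, updating $\En$, and evaluating one potential $z(a)$ each take $O(\ell^3)$ time.
The numbers $\tau_e$ never change, so line~\ref{line:random} can sample by binary search in their prefix sums.

\paragraph{Estimates.}
Orient $\Tr$ towards $\bot$.
Each tree edge has a stored voltage, and $\tilde z(a)$ is the sum of the stored voltages from $a$ to $\bot$.
Stored voltages are exact on new edges and on all edges that are not inner edges.
Suppose that a relaxation sends $h$ units of flow along a segment of resistance $t>0$.
We pick one edge $e$ of the segment with probability $r_e/t$, and change its stored voltage by $t/r_e$ times the change in its true voltage.
The other edges of the segment keep their stored voltages.
Thus, for every edge, the expected stored change equals the true change.

We keep $\tilde z$ in a balanced search tree over an Euler tour of $\Tr$, with range addition and with the maximum over the positions of live probes.
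Changing a stored voltage, adding a leaf, moving a probe, and finding the maximizer each take $O(\log Y)$ time.

\paragraph{Resets.}
To \emph{reset} a cluster $Q$ is to make its stored voltages exact, which takes $O(|Q|\polylog Y)$ time.
Divide the run into epochs, and let $\hat\En$ be the energy at the start of the current one.
When the energy falls below $\hat\En/2$ but is still above $\En_{\min}$, we reset all clusters and start a new epoch.
There are at most $\ell$ epochs, since $\En\le1/\gamma\le N\En_{\min}$.
Put
\[
 \beta:=\frac{\hat\En}{128\ell},\qquad B:=\frac{\beta^2}{8\ln(4Y^2/\delta)} .
\]
Each cluster keeps the sum of $(ht)^2$ over its segments since its last reset.
It is reset as soon as this sum exceeds $B$.

A segment in a level-$i$ cluster $Q$ has $t\le16\ell R_i$.
By \eqref{eq:charge}, $|Q|(ht)^2\le16\ell\,h^2t/\gamma$.
The sum of $h^2t$ over the segments of one relaxation is at most the decrease in energy that it causes.
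So the sum of $|Q|$ over the resets inside one epoch is at most
\[
 \frac{16\ell\hat\En}{\gamma B}=O\Bigl(\frac{\ell^3\log(Y/\delta)}{\gamma\hat\En}\Bigr)=O\bigl(N\ell\log(Y/\delta)\bigr),
\]
where we used $\hat\En\ge\En_{\min}$.
This proves the time bound.

\paragraph{Accuracy.}
Fix a copy $b$ and an index $0\le j<Y$.
Suppose that the cluster $Q$ of $b$ is created or reset between relaxations $j$ and $j+1$.
From then on, follow the total error of the stored voltages on the part inside $Q$ of the path from $b$ to $\bot$.
Stop just before the update that causes the next reset of $Q$.

Both $h$ and $t$, and hence the decision to reset, are determined before the random edge is picked.
So the error is a martingale.
Its increments are bounded by the predictable quantities $2|h|t$, whose squares sum to at most $4B$.
By the maximal form of the Azuma--Hoeffding inequality, it ever exceeds $\beta$ in absolute value with probability at most $2e^{-\beta^2/(8B)}=\delta/(2Y^2)$.

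Take a union bound over $b$ and $j$.
A path to $\bot$ meets at most $2\ell$ clusters, so at each checkpoint $|\tilde z(a)-z(a)|\le2\ell\beta=\hat\En/64\le\En/32$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:explore}]
Lemmas~\ref{lem:depth} and~\ref{lem:impl} give the size and time bounds.
Suppose that the events of Lemmas~\ref{lem:rounds} and~\ref{lem:impl} both occur.
If the algorithm returns in line~\ref{line:early}, then Lemmas~\ref{lem:pay} and~\ref{lem:dominate} give $P(\sg)\le6\ell^2\En_{\min}\le\kappa/(\gamma N)$.

Otherwise some checkpoint has $\Gamma\le\En/4$ and $\En>\En_{\min}$.
At that time the probe maximizing $\tilde z$, if there is one, has potential below $\En/16$.
So every live probe has potential at most $\En/16+2\En/32=\En/8$.
Lemmas~\ref{lem:dominate} and~\ref{lem:certificate} give $P(\sg)\le648\ell^3P_W(\sg)$ at that time.
By \eqref{eq:P}, later growth of $W$ can only increase $P_W(\sg)$.
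\end{proof}

\section{From Exploration to PageRank}\label{sec:main}

Each procedure in this section makes polylogarithmically many randomized calls.
We divide the failure probability $\delta$ evenly among them, and we analyze the event that they all succeed.

\subsection{Spreading the Source Mass}

\begin{lemma}\label{lem:flatten}
Let $\sg\ge\vzero$ have $k$ nonzero entries, and let $2\le N\le\size(V)$ be an integer.
There is a number $\Lambda(N)=O(\polylog(NZ))$ such that, with probability at least $1-\delta$ and in time $O((N+k)\polylog((N+k)Z/\delta))$, one can find $U\subseteq V$ and $\vh\ge\vzero$ with the following properties:
\begin{itemize}
\item $\size(U)\le N\Lambda(N)$, $|\supp(\vh)|\le k+N\Lambda(N)$, and $\|\vh\|_{\mC^{-1}}^2\le\|\sg\|_1^2\,\Lambda(N)/N$;
\item some $\x\ge\vzero$ supported in $U$ satisfies $\sg-\mL\x\le\vh$.
\end{itemize}
\end{lemma}

\begin{proof}
By scaling, assume $\|\sg\|_1=1$.
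Let $J:=\lceil\log_2(N^2Z)\rceil$ and $\gamma_j:=2^j/N^2$ for $0\le j\le J$, so that $Z\le\gamma_J<2Z$.
Put
\[
 I:=2\kappa(J+1),\qquad b:=\sqrt{\kappa/N},\qquad \zeta:=1/(IN).
\]
Then $I\zeta\le\min\{1,b\}$.
We use the norms $|\vg|_\gamma:=(\gamma\,\vg^\top\M_\gamma^{-1}\vg)^{1/2}$.
From $\gamma\mC\preceq\M_\gamma\preceq\M_{2\gamma}$ and $\mL\preceq2Z\mC$ we get
\begin{equation}\label{eq:norms}
 |\vg|_\gamma\le\|\vg\|_{\mC^{-1}}\le\|\vg\|_1,\qquad
 |\vg|_{2\gamma}\le\sqrt2\,|\vg|_\gamma,\qquad
 \|\vg\|_{\mC^{-1}}\le\sqrt3\,|\vg|_{\gamma_J}.
\end{equation}
Every node $v$ lies in a connected set with at most $N$ nodes and size at least $N$.
Compare $\y(v)$ with the entry of least magnitude in this set.
Since all lengths are at most $1$, every $\y$ satisfies
\[
 \y(v)^2\le\frac2N\,\y^\top\mC\y+2N\,\y^\top\mL\y=2N\,\y^\top\M_{\gamma_0}\y .
\]
By \eqref{eq:P}, it follows that $|\sg|_{\gamma_0}^2\le2/N\le b^2$.

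\paragraph{The procedure.}
We keep a moving mass $\vg\ge\vzero$ and a settled mass $\va\ge\vzero$.
Initially $\vg=\sg$, $\va=\vzero$, and $U=\varnothing$.
For each $\gamma=\gamma_0,\dots,\gamma_J$ in turn, we run a phase of $2\kappa$ steps.
A step does nothing if $\vg=\vzero$.
Otherwise it calls \Explore{} on $\vg/\|\vg\|_1$ with parameters $\gamma$ and $N$, and adds the resulting set $W$ to $U$.

Let $\y\ge\vzero$ equal $(\M_W)^{-1}\vg_W$ on $W$ and vanish elsewhere.
The step computes $\ty$ supported in $W$ with $\vzero\le\ty-\y\le\zeta'\vone$, where $\zeta':=\zeta/(6NZ)$.
It then adds $\gamma\mC\ty$ to $\va$.
It replaces $\vg$ by zero on $W$ and by $\vg+\A\ty$ outside $W$.
At the end we return $\vh:=\va+\vg$.

To find $\ty$, apply Theorem~\ref{thm:sdd} with $\mu=\zeta'/(4N^2)$ and add $\zeta'/2$ on $W$.
We check below that $\|\vg\|_1\le2$ always holds.
Since $\M\succeq\gamma\mathbf I$, the entrywise error of the solver is then at most $2\mu/\gamma\le\zeta'/2$, as needed.

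\paragraph{One step.}
Let $\vg^\circ:=\vg-\M\y$.
This vector is zero on $W$ and equals $\vg+\A\y$ elsewhere.
It is nonnegative, and $\|\vg^\circ\|_1=\|\vg\|_1-\gamma\vc^\top\y\le\|\vg\|_1$.
The new moving mass is at least $\vg^\circ$, and the increment of $\va$ is at least $\gamma\mC\y$.
In each case the excess has $\ell_1$ norm at most $\zeta$.
So $\|\vg\|_1\le1+I\zeta\le2$ throughout.
Moreover, $\vg-\mL\y=\vg^\circ+\gamma\mC\y$.
By induction, $\sg-\mL\x\le\va+\vg$, where $\x$ is the sum of the exact vectors $\y$ so far.

Expanding the quadratic form gives $P(\vg^\circ)=P(\vg)-P_W(\vg)$.
By Lemma~\ref{lem:explore}, either $|\vg|_\gamma\le2b$ or $P_W(\vg)\ge P(\vg)/\kappa$.
So after the step, $|\vg|_\gamma$ has been replaced by a value of at most
\[
 \max\Bigl\{2b,\ \Bigl(1-\frac1{2\kappa}\Bigr)|\vg|_\gamma\Bigr\}+\zeta .
\]

\paragraph{All phases.}
Suppose that a phase starts with $|\vg|_\gamma\le5b$.
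Then $|\vg|_\gamma\le6b$ during the phase, and $|\vg|_\gamma\le\max\{2b,5b/e\}+b=3b$ at its end.
By \eqref{eq:norms}, the next phase starts with a value of at most $3\sqrt2\,b\le5b$.
So these bounds hold in every phase.

In each step, $\|\gamma\mC\y\|_{\mC^{-1}}^2\le\gamma\,\y^\top\M\y=\gamma P_W(\vg)\le|\vg|_\gamma^2$.
Hence $\|\va\|_{\mC^{-1}}\le I(6b+\zeta)\le7Ib$.
At the end, $\|\vg\|_{\mC^{-1}}\le3\sqrt3\,b\le Ib$.
Thus $\|\vh\|_{\mC^{-1}}^2\le64I^2\kappa/N$.
Each step adds at most $3N$ to $\size(U)$ and at most $6N$ nodes to $\supp(\va+\vg)$.
All claims follow with $\Lambda(N):=64I^2\kappa$.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $\sg\ge\vzero$ have $k$ nonzero entries, let $\eta>0$, and put $m:=\|\sg\|_1/\eta$.
With probability at least $1-\delta$, in time $O((1+k+m)\polylog((k+m)Z/\delta))$ one can find a set $U$ with $\size(U)=O(m\polylog(mZ))$ such that some $\x\ge\vzero$ supported in $U$ satisfies $\sg-\mL\x\le\eta\vc$, or else $U=V$.
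\end{lemma}

\begin{proof}
If $m\le1$, take $U=\varnothing$.
Otherwise let $K:=\lceil\log_2(2m)\rceil$ and $\eta':=\eta/(2K)$.
Let $N\ge2$ be the least power of two with $N\ge2Km\Lambda(N)$, so that $N=O(m\polylog(mZ))$.
A graph search reading $O(N)$ entries tests whether $\size(V)<N$.
If so, we return $V$.

Otherwise start from $\sg_0:=\sg$.
For $0\le j<K$, apply Lemma~\ref{lem:flatten} to $\sg_j$, obtaining $U_j$, $\vh_j$, and $\x_j$, and set $\sg_{j+1}:=(\vh_j-\eta'\vc)_+$.
The inequality $(h-t)_+\le h^2/(4t)$ and induction give
\[
 \|\sg_{j+1}\|_1\le\frac{\|\vh_j\|_{\mC^{-1}}^2}{4\eta'}\le\frac{\|\sg_j\|_1^2}{4\|\sg\|_1}\le\frac{\|\sg_j\|_1}4 .
\]
Thus $\|\sg_K\|_1\le\eta/2$.
Summing the inequalities $\sg_j-\mL\x_j\le\eta'\vc+\sg_{j+1}$ yields $\sg-\mL\sum_j\x_j\le\eta\vc$.
We return $\bigcup_jU_j$.
\end{proof}

\subsection{Establishing the Main Results}

Both theorems follow from the next lemma.

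\begin{lemma}\label{lem:master}
Let $\vs$ be a source distribution with $k$ nonzero entries, and let $\alpha,\rho,\eta,\delta\in(0,1)$.
With probability at least $1-\delta$, in time $O((k+\size(S^*))\polylog(kZ/(\alpha\rho\eta\delta)))$ one can find $\ty$ with
\[
 \vzero\le\ty\le\y^*,\qquad \vzero\le\vr(\ty)\le(\rho+\eta)\vd .
\]
\end{lemma}

\begin{proof}
Let $\eta_j:=(3/4)^j$, $\zeta_j:=\eta_j/(4Z)$, $\vt_j:=\rho\vd+\eta_j\vc$, and $\y_j:=\y^{\vt_j}$.
Lemma~\ref{lem:least} gives $\y_j\le\y^*$.
For $j=0,1,\dots$, we compute a set $U_j$ and a vector $\ty_j\ge\vzero$ supported in $U_j$ with $\|\ty_j-\y_j\|_\infty\le\zeta_j$.
Since $\vs\le\vc$, we have $\y_0=\vzero$, and we start with $U_0=\varnothing$ and $\ty_0=\vzero$.

Given $\ty_j$, form the excess
\[
 \sg_j:=\bigl(\vr(\ty_j)-\rho\vd-\tfrac12\eta_j\vc\bigr)_+ .
\]
The residues of $\ty_j$ and $\y_j$ differ entrywise by at most $2\zeta_j\vd\le\frac12\eta_j\vc$.
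Hence $\sg_j\le(\vr(\y_j)-\rho\vd)_+\le\eta_j\vc$.
If $v\notin S^*$, then $\y_j(v)=\y^*(v)=0$, and so $\vr(\y_j)(v)\le\vr(\y^*)(v)\le\rho\vd(v)$.
Therefore $\sg_j$ is supported in $S^*$, and
\[
 \|\sg_j\|_1\le\eta_j\size(S^*).
\]
Apply Lemma~\ref{lem:spread} to $\sg_j$ with parameter $\eta_j/4$.
In this call $m\le4\size(S^*)$.
Let $U_{j+1}$ be the union of $U_j$ and the returned set.

We claim that $\supp(\y_{j+1})\subseteq U_{j+1}$.
This is clear if the returned set is $V$.
Otherwise the vector $\x$ of Lemma~\ref{lem:spread} satisfies
\[
 \vr\Bigl(\ty_j+\frac{\x}{1-\alpha}\Bigr)\le\vr(\ty_j)-\mL\x
 \le\rho\vd+\tfrac12\eta_j\vc+\sg_j-\mL\x\le\vt_{j+1},
\]
and the claim follows from Lemma~\ref{lem:least}.
Lemma~\ref{lem:restricted} now provides $\ty_{j+1}$.

We stop at the first $J$ with $\eta_J\le\eta/2$ and output $\ty:=(\ty_J-\zeta_J\vone)_+$.
Then $\vzero\le\y_J-\ty\le2\zeta_J\vone$.
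So $\ty\le\y^*$, and the residues of $\ty$ and $\y_J$ differ by at most $2\zeta_J\vd\le\frac12\eta_J\vc$.
This gives $\vr(\ty)\le(\rho+\eta)\vd$.
On $\supp(\ty)$ we have $\vr(\y_J)=\vt_J$, so $\vr(\ty)\ge\rho\vd$ there.
Off the support, the residue is nonnegative because $\ty\ge\vzero$.

There are $O(\log(2/\eta))$ iterations.
Each adds $O(\size(S^*)\polylog(Z/\rho))$ to $\size(U_j)$, and the time bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Apply Lemma~\ref{lem:master} with $\eta:=\min\{\rho,\xi\}$, and return $\tilde\x:=\alpha\ty$.
The ACL guarantee follows from \eqref{eq:invariant}.
The gradient of $\varphi_{\rho\vd}$ at $\ty$ is $\rho\vd-\vr(\ty)$.
By convexity and $\vzero\le\ty\le\y^*$,
\[
 \psi_\rho(\tilde\x)-\psi_\rho(\x^*)\le\alpha^2\bigl(\vr(\ty)-\rho\vd\bigr)^\top(\y^*-\ty)\le\alpha^2\eta\,\vd^\top\y^*\le\alpha\eta\le\xi .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ACL}]
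Let $\rho:=\eps/2$, $\eta:=\eps/4$, and $\alpha_0:=\eps^2/16$.
If $\alpha\ge\alpha_0$, apply Lemma~\ref{lem:master} and return $\alpha\D\ty$.
Its support has volume at most $2/\eps$, and the dependence on $\alpha$ is absorbed by $\polylog(1/\eps)$.

If $\alpha<\alpha_0$, apply the lemma with $\alpha_0$ in place of $\alpha$.
This gives $\ty\ge\vzero$, with support volume at most $2/\eps$, such that $\vr_0:=\vs-\mL_{\alpha_0}\ty$ lies between $\vzero$ and $\frac34\eps\vd$.
Write $\ty=\y'+h\vone$ with $h:=\min\ty$.
Note that $h=0$ unless $\supp(\ty)=V$, which we can test by scanning the edges incident to the support.
Since $(1-\alpha_0)\mL\ty\le\vs$, Lemma~\ref{lem:range} gives $\|\y'\|_\infty\le4/\eps$.

Let $\y:=\y'+(\alpha_0/\alpha)h\vone$, which has the same support as $\ty$.
Using $\mL_\alpha\vone=\alpha\vd$, we obtain
\[
 \vs-\mL_\alpha\y=\vr_0+(\alpha_0-\alpha)\A\y' .
\]
The last term lies between $\vzero$ and $\frac14\eps\vd$.
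By \eqref{eq:invariant}, $\alpha\D\y$ is the required vector.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Faster PageRank-Nibble}

On an unweighted graph, \Nibble{} takes a seed node, a conductance parameter $\phi$, and a scale $b$.
Any set that it returns has conductance below $\phi$ and volume above $2^{b-1}$.

\begin{corollary}
With probability at least $1-\delta$, \Nibble{} can be run in time
\[
 O\Bigl(2^b\log n\cdot\polylog\frac{2^b\log n}{\delta}\Bigr)
\]
for every $\phi$, with the guarantees of \cite[Theorem~6.2]{ACL07} unchanged.
\end{corollary}

\begin{proof}
The algorithm sweeps one ACL $\eps$-approximate PageRank vector with $\eps=\Theta(1/(2^b\log n))$.
Its analysis applies to any such vector, and lazy walks are handled by a change of $\alpha$; see \cite[Section~4.1]{CWY26}.
We compute the vector by Theorem~\ref{thm:ACL}.
The sweep takes $O(\eps^{-1}\log(2/\eps))$ time.
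\end{proof}

\subsection{Strongly Local Flow Diffusion}

After scaling the total source mass to $1$, the dual of $\ell_2$-norm flow diffusion with sink capacities $\rho\vd$~\cite{FWY20,CPW21} asks to minimize
\[
 \varphi^0(\y):=\tfrac12\y^\top\mL\y+(\rho\vd-\vs)^\top\y
\]
over $\y\ge\vzero$.
Assume $\rho\vol(V)>1$.
Subtracting a positive constant from $\y$ then decreases $\varphi^0$.
So the minimizer $\y^0$ has a zero entry and is unique.
Let $S^0:=\supp(\y^0)$.

\begin{corollary}
Let $\vs$ have $k$ nonzero entries, and let $\rho,\xi,\delta\in(0,1)$.
With probability at least $1-\delta$, in time $O((k+\size(S^0))\polylog(kZ/(\rho\xi\delta)))$ one can find $\ty$ with $\vzero\le\ty\le\y^0$ and $\varphi^0(\ty)-\varphi^0(\y^0)\le\xi$.
\end{corollary}

\begin{proof}
By optimality, $\vzero\le\vs-\mL\y^0\le\rho\vd$, and the upper bound is tight on $S^0$.
So $\vol(S^0)\le1/\rho$, and Lemma~\ref{lem:range} gives $\|\y^0\|_\infty\le1/\rho$.
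Apply Lemma~\ref{lem:master} with $\alpha:=\xi\rho^3/2$ and $\eta:=\xi\rho^2/2$.
Since $\vr(\y^0)=\vs-\mL\y^0-\alpha\A\y^0\le\rho\vd$, Lemma~\ref{lem:least} gives $\y^*\le\y^0$.
In particular $S^*\subseteq S^0$, which proves the time bound.
Finally, $\vs-\mL\ty-\rho\vd\le(\eta+\alpha/\rho)\vd$.
By convexity, the objective error is at most $(\eta+\alpha/\rho)\,\vd^\top\y^0\le\xi$.
\end{proof}

\subsection{Faster Effective Resistance Estimation}

Let $u$ and $v$ be distinct nodes of an unweighted graph, and let $d:=\min\{\vd(u),\vd(v)\}$.
Suppose that we are given a lower bound $\lambda>0$ on the spectral gap of the normalized Laplacian, and an accuracy $\epsilon\in(0,1]$.
The truncation length of \cite{CWY26} is
\[
 L:=\max\Bigl\{1,\Bigl\lceil\frac2\lambda\ln\Bigl(\frac{2}{\epsilon\lambda}\Bigl(\frac1{\vd(u)}+\frac1{\vd(v)}\Bigr)\Bigr)\Bigr\rceil\Bigr\}.
\]

\begin{corollary}
With probability at least $1-\delta$, the effective resistance between $u$ and $v$ can be estimated to additive error $\epsilon$ in time
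\[
 O\Bigl(\min\Bigl\{\frac{L}{\epsilon^{2/3}},\frac{L^{3/2}}{\epsilon\sqrt d}\Bigr\}\polylog\frac{L}{\epsilon\delta}+1\Bigr).
\]
\end{corollary}

\begin{proof}
We use the reduction in \cite[Section~5]{CWY26}.
It returns $0$ if $d\ge4L/\epsilon$.
Otherwise, for any $\theta\in(0,1]$, it needs $O(\log(2L/\epsilon))$ ACL $\theta$-approximations, for sources of mass $O(\log(2L/\epsilon))$ with $\tO(1/\theta)$ nonzero entries.
It also needs $\tO(L+L^3\epsilon^{-2}\min\{\theta^2,\theta/d\})$ time for random walks.
By Theorem~\ref{thm:ACL} and rescaling, the approximations take $\tO(1/\theta)$ time.
Choose $\theta:=\frac12\max\{\epsilon^{2/3}/L,\ \epsilon\sqrt d/L^{3/2}\}$.
Since $d<4L/\epsilon$, we have $\theta\le1$, and the additive term $L$ is absorbed.
\end{proof}

\end{document}
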